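\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assump}[equation]{Assumption}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spa}{span}

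\title[Exact Controllability by Finitely Many Modes]{Quantitative Saturation and Exact Controllability of the Navier--Stokes Equations by Finitely Many Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a force confined to a fixed finite set of Fourier modes can bring the 2D or 3D Navier--Stokes flow on the torus exactly to rest, from any $H^1$ state and in any prescribed time. The condition on the modes is the one known to give approximate controllability, and it is also necessary. Four scalar controls suffice in two dimensions and twelve in three, at every viscosity. The proof rests on a quantitative form of H\"ormander's condition. The same criterion gives exact null controllability of the Boussinesq equations through four temperature modes, exact controllability to every strong Navier--Stokes trajectory on $\T^d$ with $2d-1$ scalar controls, and local exact null controllability in no-slip domains with finitely many actuators placed in an arbitrary open set.
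\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the low mode control problem for viscous fluids can be solved exactly. We consider the Navier--Stokes equations
\begin{equation}\label{eq:NS}
\partial_t u+u\cdot\nabla u-\nu\Delta u+\nabla p=\eta,\qquad \nabla\cdot u=0,
\end{equation}
in dimension $d=2$ or $3$, where the control $\eta(t)$ must lie in a fixed finite-dimensional space $E$. Only finitely many functions of time are at our disposal, and we ask that infinitely many Fourier coefficients of $u(T)$ take prescribed values.

The study of \eqref{eq:NS} under low mode forcing was begun by Agrachev and Sarychev \cite{AS05,AS06} and carried to three dimensions by Shirikyan \cite{Shi06,Shi07} and Nersesyan \cite{Ner15}. Glatt-Holtz, Herzog and Mattingly \cite{GHM} recast it as a general theory of scaling and saturation, added the Boussinesq equations to the examples, and related it to the hypoelliptic theory of \cite{HM06}. See \cite{Agr14} for open problems, and \cite{NR25,BDP26} for later developments. Under a bracket condition of H\"ormander type, this theory shows that a target can be reached approximately, and that any finite-dimensional projection of it can be reached exactly.

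Exact controllability is also known for \eqref{eq:NS}, in the form appropriate to a smoothing equation: one can reach the state of rest, or join a given trajectory \cite{CF96,FI99,FGIP04,CL14,CMS20}. These results use controls ranging over an infinite-dimensional space at each time. Finitely many actuators give exponential stabilization \cite{BT04}, while the finite-time stabilization of \cite{Xia23} uses more and more of them as the final time approaches.

There are good reasons to doubt that the two theories can be combined. If the nonlinearity is dropped from \eqref{eq:NS}, no finite-dimensional $E$ gives null controllability on the torus, since some eigenfunction is orthogonal to $E$. The moment method, which succeeds in one space dimension \cite{FR71}, breaks down in any domain of higher dimension because the reciprocals of the eigenvalues are not summable \cite{AI95}. If the viscosity is dropped instead, exact controllability fails again \cite{Shi08}. We show that the two terms together achieve what neither does alone. In each of the following results the space $E$ is independent of $\nu$, of $T$ and of the data, and the controls are smooth.
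\begin{itemize}
\item[(a)] On $\T^d$, let $E$ consist of the Fourier modes with wave vectors in a finite set $\cZ$. Every mean-zero $H^1$ state can be driven exactly to rest in every time $T>0$ if and only if $\cZ$ generates $\Z^d$ and, when $d=2$, contains two vectors of different lengths (Theorem~\ref{thm:NS}).
\item[(b)] The 2D Boussinesq equations can be driven exactly to rest, from any state and in any time, by heating four Fourier modes (Theorem~\ref{thm:B}).
\item[(c)] On $\T^d$ there is an explicit space $E$ of dimension $2d-1$ with which any state can be driven exactly onto any strong unforced trajectory, in any time (Theorem~\ref{thm:traj}).
\item[(d)] In a smooth bounded domain with no-slip walls, $7$ actuators if $d=2$, or $12$ if $d=3$, supported in any given open set, drive small states exactly to rest in any time and arbitrary states in finite time (Theorem~\ref{thm:wall}).
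\end{itemize}
To our knowledge these are the first exact controllability results for \eqref{eq:NS} with a fixed finite-dimensional space of controls.

All four follow from one abstract statement, Theorem~\ref{thm:abs}. H\"ormander's condition asks that the controls reach every direction. We ask that they reach directions of frequency $N$ at a cost that is small compared with the dissipation at that frequency.

Several ingredients are borrowed. Linearizing along a closed trajectory is Coron's return method \cite{Cor07}. It was applied to low mode forcing by Nersesyan \cite{Ner21}, who obtained approximate controllability; this is the earlier work closest to ours in method. Alternating control with free decay is the strategy of Lebeau and Robbiano \cite{LR95}; see also \cite{Mar26}. The lattice moves of Section~\ref{sec:NS} come from \cite{Rom04,HM06}. The determinant count in Lemma~\ref{lem:select} is the elliptical potential argument of learning theory \cite{APS11}. Moving actuators for the heat equation were studied in \cite{Kha01,CZ05}. In (c) and (d) the actuators are fixed, and the fluid is made to move past them.

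We do not know whether low modes alone allow one to join an arbitrary trajectory: the space in (c) contains profiles with full spectrum. We also do not treat a background force outside $E$.

Section~\ref{sec:heur} explains the argument informally. Section~\ref{sec:abs} contains the abstract criterion, and Section~\ref{sec:ex} verifies it in the four examples. Two estimates on propagation of smallness are proved in the appendix.

\section{Heuristics and Outline of the Method}\label{sec:heur}

Write \eqref{eq:NS} on the torus as $\dot u+Au+B(u,u)=\eta$, and put $Q(u,v)=B(u,v)+B(v,u)$.

\subsection{Pulses}
The scalings of \cite{GHM} produce new directions through limits in which the control becomes large. Such limits cannot be repeated infinitely often with a bounded control. We use small motions instead. If $\sigma\in E$ is a single Fourier mode, then $B(\sigma,\sigma)=0$. Hence $a(t)\sigma$ is an exact controlled solution for every compactly supported function $a$. We call it a pulse. A pulse returns the fluid exactly to rest, but it acts on a perturbation $w$, to leading order, by
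\[
w\mapsto w-\Big(\int a\,dt\Big)Q(\sigma,w).
\]
This shifts part of $w$ by one step in the frequency lattice. A perturbation created in $E$ therefore reaches frequency $N$ after about $N$ pulses. If each has size $\exp(-\log^2N)$, the total attenuation is $\exp(-CN\log^2N)$.

\subsection{Cost against dissipation}
Suppose that all frequencies up to $N$ in a state of size $\delta$ can be cancelled at cost $K\delta$, where $K=\exp(CN\log^2N)$. If we then wait for a time $t$, the state has size about
\[
Ke^{-N^2t}\delta+K^2\delta^2 .
\]
For $\delta=\exp(-N^{3/2})$ and $t=N^{-1/4}$ this is at most $\delta^{3/2}$. We may repeat the step with $N$ growing geometrically. The times are summable, and the controls tend to zero with all their derivatives.

\subsection{One trajectory for all directions}
Different directions require different trains of pulses, and each train disturbs the effect of the earlier ones. We therefore choose the trains backward in time, each one aimed at a direction that the later ones control poorly. A Gram determinant grows by a fixed factor at each choice, so that polynomially many trains suffice.

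\subsection{Moving the fluid past an actuator}
In results (c) and (d), pulses are replaced by small rigid displacements of the fluid. Seen from the fluid, a fixed actuator $b$ becomes $b(\cdot+y)$. Its effect in a given direction is an analytic function of $y$, and propagation of smallness bounds the cost.

\section{Quantitative Saturation in Infinite Dimensions}\label{sec:abs}

\subsection{General setting}
Let $D$ be a torus or a smooth bounded domain, and let $H$ be a closed subspace of $L^2(D;\R^n)$ with norm $\|\cdot\|$. Let $A$ be a nonnegative self-adjoint operator on $H$ with compact resolvent. Put $V=\mathcal D(A^{1/2})$ and $\|u\|_V=\|(1+A)^{1/2}u\|$. We write $H_N$ for the span of the eigenvectors of $A$ with eigenvalue at most $N^2$, and $P_N$ for the orthogonal projection onto it. Given a finite-dimensional space $E\subset H$, consider
\begin{equation}\label{eq:abs}
\dot u+Au+Gu+B(u,u)=\eta,\qquad \eta(t)\in E .
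\end{equation}

\begin{assump}\label{ass}
The operator $G$ is bounded on $H$, and $\dim H_N\le CN^3$ for $N\ge1$. The bilinear map $B:V\times V\to V'$ and $Q(u,v)=B(u,v)+B(v,u)$ satisfy, for $0<t\le1$,
\begin{equation}\label{eq:B}
\|e^{-tA}B(u,v)\|_V\le Ct^{-3/4}\|u\|_V\|v\|_V,\qquad
|\ip{Q(u,v)}{\varphi}|\le C\|u\|_{L^\infty}\|v\|\,\|\varphi\|_V .
\end{equation}
\end{assump}

This holds in all our examples. The first bound in \eqref{eq:B} follows from $\|u\cdot\nabla v\|_{L^{3/2}}\le\|u\|_{L^6}\|\nabla v\|$ and $\mathcal D(A^{1/4})\subset L^3$. The second is an integration by parts.

A solution of \eqref{eq:abs} is an element of $C([0,T];V)$ satisfying Duhamel's formula. We recall some standard consequences of \eqref{eq:B}. Solutions are unique. Existence on $[0,T]$ persists, with locally Lipschitz dependence, under small changes of $u(0)$ in $V$ and of $\int_0^te^{-(t-r)A}\eta(r)\,dr$ in $C([0,T];V)$. Let $J_{s,t}$ denote the propagator of the linearized equation
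\begin{equation}\label{eq:lin}
\dot w+Aw+Gw+Q(u,w)=0 .
\end{equation}
For $0<t-s\le1$ we have
\begin{equation}\label{eq:J}
\|J_{s,t}\|_{V\to V}\le C,\qquad \|J_{s,t}\|_{H\to V}\le C(t-s)^{-1/2},\qquad \|J_{s,t}\|_{H\to H}\le e^{C(t-s)} .
\end{equation}
The first two constants depend on $\sup\|u\|_V$, and the last on $\sup\|u\|_{L^\infty}$.

\subsection{The quantitative H\"ormander condition}
Fix a solution $\hat u$ of \eqref{eq:abs} on $[0,T]$ with $\eta=0$ which is bounded in $L^\infty$. Its propagator is denoted by $\hat J_{s,t}$. Throughout, $N$ is a large real parameter, and constants do not depend on it. We set
\[
\eps=\exp(-\log^2N),\qquad \mu=\exp(-N^{5/4}),\qquad
\tn{\eta}=\max_{0\le q\le\sqrt{\log N}}\ \sup_t\|\partial_t^q\eta(t)\| .
\]

\begin{definition}\mbox{}
\begin{itemize}
\item[(i)] A \emph{loop} on $[s,t]$ is a control $\zeta\in C_c^\infty((s,t);E)$ which steers $\hat u(s)$ to $\hat u(t)$.
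\item[(ii)] A \emph{class of small loops} is a set $\cL_N$ of loops with $\tn{\zeta}\le1/N$ which contains $0$ and is closed under sums of loops on non-overlapping intervals.
\item[(iii)] A unit vector $\varphi\in H$ is \emph{slow} if $\|\varphi-P_N\varphi\|\le1/2$. In the case $\hat u=0$, $G=0$ we require $\varphi\in H_N$.
\end{itemize}
\end{definition}

\begin{definition}\label{def:QH}
The \emph{quantitative H\"ormander condition} holds along $\hat u$ if there are $m\ge10$ and classes of small loops $\cL_N$ with the following property for all large $N$. Suppose that
\[
I=[s,s+N^{-m}]\subset[s,t_1]\subset[0,T],\qquad t_1-s\le N^{-4},
\]
that $\zeta'\in\cL_N$ is a loop on $[s+N^{-m},t_1]$, and that $\varphi$ is slow. Then there are a loop $\zeta\in\cL_N$ on $I$ and a smooth control $\eta$ supported in the interior of $I$, with $\tn{\eta}\le1$, such that
\begin{equation}\label{eq:QH}
\Big|\int_I\ip{J_{r,t_1}\eta(r)}{\varphi}\,dr\Big|\ge\mu .
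\end{equation}
Here $J$ is the propagator along the trajectory of $\zeta+\zeta'$.
\end{definition}

The loop is allowed to depend on $\varphi$, which is what makes the condition easy to check. Two observations will be used in doing so.

\begin{remark}\label{rem:bump}
All cutoff functions of time below are fixed functions $Y$ with $|Y^{(q)}|\le C^{q+1}(q!)^2$. If $\tau\ge N^{-C}$, the derivatives of $Y(\cdot/\tau)$ of order at most $\sqrt{\log N}+C$ are bounded by $\exp(C\log^{3/2}N)$. A control built from such functions and carrying a factor $\eps N^C$ therefore satisfies $\tn{\cdot}\le1/N$ for large $N$. We fix one such function $\chi\ge0$, compactly supported in $(0,1)$, with $\int\chi=1$.
\end{remark}

\begin{lemma}\label{lem:persist}
Let $\varphi$ be slow and $0\le t-r\le N^{-4}$. Along any trajectory with a fixed bound in $L^\infty$ we have $\ip{J_{r,t}^*\varphi}{P_N\varphi}\ge1/4$ for large $N$.
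\end{lemma}

\begin{proof}
Put $\varphi'=P_N\varphi$, so that $\|\varphi'\|\ge\sqrt3/2$. Testing \eqref{eq:lin} with $\varphi'$ gives $\|J_{r,t}^*\varphi'-\varphi'\|\le CN^2(t-r)$. By \eqref{eq:J}, $\|J^*_{r,t}(\varphi-\varphi')\|\le\frac12+o(1)$. The pairing is thus at least $\frac{\sqrt3}2\big(\frac{\sqrt3}2-\frac12\big)-o(1)$, which exceeds $1/4$.
\end{proof}

\subsection{Exact controllability}

\begin{theorem}\label{thm:abs}
Suppose that Assumption~\ref{ass} holds and that the quantitative H\"ormander condition holds along $\hat u$. Then there is $\delta_0>0$ such that every $u_0$ with $\|u_0-\hat u(0)\|_V\le\delta_0$ is steered to $u(T)=\hat u(T)$ by some control in $C_c^\infty((0,T);E)$.
\end{theorem}

We need two lemmas. The first isolates the directions that have to be controlled. The second controls all of them along a single loop.

\begin{lemma}\label{lem:slow}
Let $N$ be large, $\gamma=\exp(-2N^{3/2})$ and $\frac14N^{-1/4}\le t_2-t_1\le1$. There is a subspace $S\subset H$ of dimension at most $CN^3$, all of whose unit vectors are slow, such that
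\[
\|\hat J_{t_1,t_2}w\|\le\gamma\|w\|\qquad\text{for all }w\perp S .
\]
\end{lemma}

\begin{lemma}[Selection Lemma]\label{lem:select}
Assume the quantitative H\"ormander condition. Let $N$ be large, let $t_1-t_0=N^{-4}$, and let $\Pi$ be the orthogonal projection onto a space $S$ as in Lemma~\ref{lem:slow}. There is a loop $\zeta\in\cL_N$ on $[t_0,t_1]$, with propagator $J$, such that for every $y\in S$ some $\eta\in C_c^\infty((t_0,t_1);E)$ satisfies
\[
\Pi\int_{t_0}^{t_1}J_{r,t_1}\eta(r)\,dr=y,\qquad \tn{\eta}\le\|y\|/\mu .
\]
\end{lemma}

We first deduce the theorem, and then prove the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
Consider one stage $[t_0,t_3]\subset[0,T]$, with
\[
t_1=t_0+N^{-4},\qquad t_2=t_0+\tfrac12N^{-1/4},\qquad t_3=t_0+N^{-1/4}.
\]
Suppose that $w_0=u(t_0)-\hat u(t_0)$ satisfies $\|w_0\|_V\le\delta:=\exp(-N^{3/2})$. Take $S$ and $\zeta$ from the two lemmas, and let $\bar u$ be the trajectory of $\zeta$. Then $\|\bar u-\hat u\|_V\le C/N$, and $\bar u=\hat u$ on $[t_1,t_3]$.

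Choose $\eta$ by Lemma~\ref{lem:select} with $y=-\Pi J_{t_0,t_1}w_0$, and put
\[
w(t)=J_{t_0,t}w_0+\int_{t_0}^tJ_{r,t}\eta(r)\,dr .
\]
Then $\tn{\eta}+\sup\|w\|_V\le C\delta/\mu$ and $w(t_1)\perp S$. Lemma~\ref{lem:slow} on $[t_1,t_2]$ and the smoothing bound in \eqref{eq:J} on $[t_2,t_3]$ give
\[
\|w(t_3)\|_V\le CN^{1/8}\gamma\delta/\mu .
\]

Now apply the control $\zeta+\eta$ in \eqref{eq:abs}. The solution is $u=\bar u+w+z$, where $z(t_0)=0$ and
\[
\dot z+Az+Gz+Q(\bar u,z)=-B(w+z,w+z).
\]
By \eqref{eq:B} and the contraction principle, $z$ exists on $[t_0,t_3]$ and $\|z\|_V\le C(\delta/\mu)^2$. For large $N$ we conclude that
\begin{equation}\label{eq:stage}
\|u(t_3)-\hat u(t_3)\|_V\le CN^{1/8}\gamma\delta/\mu+C(\delta/\mu)^2\le\exp\big(-(5N/4)^{3/2}\big).
\end{equation}
Moreover $\tn{\zeta+\eta}\le2/N$, and $\|u-\hat u\|_V\le C/N$ throughout the stage.

Let $N_i=(5/4)^iN_0$, with $N_0$ so large that the above applies and $T_0=\sum_iN_i^{-1/4}<T$. Put $\delta_0=\exp(-N_0^{3/2})$. By \eqref{eq:stage} we can run the stages with parameters $N_0,N_1,\dots$ one after another. As $t\uparrow T_0$, the difference $u-\hat u$ tends to zero in $V$, and every derivative of the control tends to zero. We extend the control by zero, and $u$ by $\hat u$.
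\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
The operator $J=\hat J_{t_1,t_2}$ is compact on $H$. Let $S$ be spanned by the eigenvectors of $J^*J$ with eigenvalue at least $\gamma^2$. The bound on $S^\perp$ is then immediate. If $\hat u=0$ and $G=0$, then $S$ is a spectral subspace of $A$ with eigenvalues at most $8N^{7/4}$, so $S\subset H_N$.

In general we use the Dirichlet quotient, as in \cite{BT73}. A unit vector $\varphi\in S$ can be written as $J^*\psi$ with $\|\psi\|\le1/\gamma$. By \eqref{eq:B}, the function $\phi(r)=\hat J^*_{t_2-r,t_2}\psi$ solves
\[
\dot\phi+(1+A)\phi=F,\qquad \|F\|\le C\|\phi\|_V .
\]
It does not vanish on $[0,t_2-t_1]$, since its final value is $\varphi$. Put $\Lambda=\|\phi\|_V^2/\|\phi\|^2$ and $\rho=(1+A-\Lambda)\phi$. For $r>0$,
\[
\dot\Lambda=\frac{-2\|\rho\|^2+2\ip{\rho}{F}}{\|\phi\|^2}\le C\Lambda,\qquad
\frac{d}{dr}\log\|\phi\|\le-\frac\Lambda2+C .
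\]
The first inequality gives $\Lambda(r)\ge c\|\varphi\|_V^2$. The second then gives
\[
c(t_2-t_1)\|\varphi\|_V^2\le\log(1/\gamma)+C .
\]
Thus $\|\varphi\|_V^2\le CN^{7/4}\le N^2/4$, and $\varphi$ is slow. In particular $P_N$ is injective on $S$, which bounds the dimension.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Let $n=\lceil N^5\rceil$. The intervals $I_i=[t_1-iN^{-m},t_1-(i-1)N^{-m}]$, $1\le i\le n$, lie in $[t_0,t_1]$ and are numbered backward in time. We choose successively a loop $\zeta_i$ and a control $\eta_i$ on $I_i$, with $\tn{\eta_i}\le1$, and put
\[
g_i=\Pi\int_{I_i}J_{r,t_1}\eta_i(r)\,dr .
\]
Every loop ends on $\hat u$. Hence $g_i$ depends only on $\eta_i$ and $\zeta_1,\dots,\zeta_i$, and is not affected by subsequent choices. By \eqref{eq:J}, $\|g_i\|\le1$.

Suppose that the first $i-1$ choices have been made. If
\begin{equation}\label{eq:frame}
\sum_{l<i}\ip{g_l}{\varphi}^2\ge\mu^2\qquad\text{for every unit vector }\varphi\in S,
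\end{equation}
we stop. Otherwise we take a unit vector $\varphi_i\in S$ violating \eqref{eq:frame}, and use Definition~\ref{def:QH} to choose $\zeta_i,\eta_i$ with $|\ip{g_i}{\varphi_i}|\ge\mu$.

Consider the operators $\Gamma_i=\mu^2\,\mathrm{Id}+\sum_{l\le i}g_l\otimes g_l$ on $S$. By the Cauchy--Schwarz inequality,
\[
\frac{\det\Gamma_i}{\det\Gamma_{i-1}}=1+\ip{\Gamma_{i-1}^{-1}g_i}{g_i}
\ge1+\frac{\ip{g_i}{\varphi_i}^2}{\ip{\Gamma_{i-1}\varphi_i}{\varphi_i}}\ge\frac32 .
\]
If $n$ choices were made, we would have
\[
(3/2)^n\le(1+n/\mu^2)^{\dim S}\le\exp(CN^{17/4}),
\]
which is false for large $N$. So the procedure stops, and we let $\zeta$ be the sum of the chosen loops. By \eqref{eq:frame}, every $y\in S$ equals $\sum c_lg_l$ with $\sum c_l^2\le\|y\|^2/\mu^2$. The $\eta_l$ have disjoint supports, so $\eta=\sum c_l\eta_l$ has the required properties.
\end{proof}

\section{Examples}\label{sec:ex}

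We now verify Definition~\ref{def:QH} in four settings. For \eqref{eq:NS} we take $\nu=1$. This loses nothing, since the substitution $u(t)=\nu\tilde u(\nu t)$ leaves $E$ unchanged.

\subsection{Chains of Fourier modes}
We begin with a criterion common to the first two examples. In both, $D=\T^d=(\R/2\pi\Z)^d$, $\hat u=0$, and the equation commutes with translations. The space $H$ is the orthogonal sum of the spaces $F_k=F_{-k}$, $k\ne0$, of fields with wave vectors $\pm k$. These spaces are preserved by $L=A+G$, and we write $\Pi_k$ for the projection onto $F_k$.

Let $N^{-m-2}\le\tau\le N^{-m}$; all statements below are uniform in $\tau$. A \emph{pulse} with wave vector $j$ is a loop $\zeta$ of duration $\tau$ with $\tn\zeta\le1/N$, whose trajectory $\bar u$ stays in $F_j$ and satisfies $\|\bar u\|\le\eps N^C$. In each example we specify a family of pulses, invariant under translations in space and time, with $j$ in a fixed finite set. The class $\cL_N$ consists of sums of such pulses on non-overlapping intervals.

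Write $J^{\bar u}$ for the propagator across a pulse. Let $v\in F_l$ with $|l|\le CN$, and let $k=l+j$ with $l,j$ linearly independent. Duhamel's formula, applied twice, gives
\begin{equation}\label{eq:transfer}
\Pi_kJ^{\bar u}v=\cT^{\bar u}v+O(\eps^2N^C)\|v\|,\qquad
\cT^{\bar u}v=-\Pi_k\int_0^\tau e^{-(\tau-r)L}Q(\bar u(r),e^{-rL}v)\,dr .
\end{equation}
Let $\cK_i$ be the closed convex hull of the vectors
\begin{equation}\label{eq:K}
J^{\bar u_i}\cdots J^{\bar u_1}\int_0^\tau e^{-(\tau-r)L}\eta(r)\,dr,
\end{equation}
where $\bar u_1,\dots,\bar u_i$ are pulses of duration $\tau$, $\eta\in C_c^\infty((0,\tau);E)$ and $\tn\eta\le1$. This set is symmetric and translation invariant. Since $\Pi_kw$ is the average of $2\cos(k\cdot y)\,w(\cdot+y)$ over $y\in\T^d$, we have
\begin{equation}\label{eq:proj}
\Pi_k\cK_i\subset2\cK_i .
\end{equation}

\begin{definition}
The move $l\to k=l+j$ is \emph{admissible} if for each unit vector $\varphi\in F_k$ there are a pulse $\bar u$ and a unit vector $v\in F_l$ with $\ip{\cT^{\bar u}v}{\varphi}\ge\eps N^{-C}$. A wave vector $k_0$, independent of $N$, is a \emph{seed} if for some $i_0\le2$ the set $\cK_{i_0}$ contains the ball of radius $\eps^6$ in $F_{k_0}$.
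\end{definition}

\begin{lemma}\label{lem:chain}
Suppose that, for large $N$, every $k$ with $0<|k|\le N$ is reached from a seed by at most $CN$ admissible moves. Then the quantitative H\"ormander condition holds along $\hat u=0$.
\end{lemma}

\begin{proof}
Suppose that $\cK_i$ contains the ball of radius $\rho$ in $F_l$, and that $l\to k$ is admissible. We have $J^{\bar u}\cK_i\subset\cK_{i+1}$. By \eqref{eq:transfer} and \eqref{eq:proj}, the support function of the closed convex set $\cK_{i+1}\cap F_k$ is at least $\rho\eps^2$ on unit vectors of $F_k$. So this set contains the ball of radius $\rho\eps^2$.

Let $I,\zeta',\varphi$ be as in Definition~\ref{def:QH}, and put $\psi=J^*_{s+N^{-m},t_1}\varphi$. This vector does not depend on the loop to be chosen on $I$. By Lemma~\ref{lem:persist}, $\|\Pi_k\psi\|\ge cN^{-3/2}$ for some $|k|\le N$. Take a chain of $\ell\le CN$ moves from a seed to $k$, and cut $I$ into $i_0+\ell+1$ pieces of equal length $\tau$. The set $\cK_{i_0+\ell}$ contains the ball of radius $\eps^{2\ell+6}$ in $F_k$. Hence one of the vectors \eqref{eq:K} has inner product at least
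\[
cN^{-3/2}\eps^{2\ell+6}\ge\exp(-CN\log^2N)\ge\mu
\]
with $\psi$. This is \eqref{eq:QH}.
\end{proof}

\subsection{The 2D and 3D Navier--Stokes equations with low mode forcing}\label{sec:NS}

\subsubsection*{Mathematical formulation}
Let $d\in\{2,3\}$, and let $H$ be the space of mean-zero, divergence-free fields in $L^2(\T^d;\R^d)$. We take $A=-\Delta$, $G=0$ and $B(u,v)=\mathbf P(u\cdot\nabla v)$, where $\mathbf P$ is the Leray projection. For a finite set $\cZ\subset\Z^d\setminus\{0\}$ put
\[
E=\spa\bigcup_{j\in\cZ}F_j .
\]
We may assume that $\cZ=-\cZ$.

\subsubsection*{Statement of the main result}

\begin{theorem}\label{thm:NS}
For every $\nu>0$ the following are equivalent.
\begin{itemize}
\item[(i)] The set $\cZ$ generates the group $\Z^d$ and, if $d=2$, contains two vectors of different lengths.
\item[(ii)] For every $u_0\in V$ and every $T>0$ there is $\eta\in C_c^\infty((0,T);E)$ such that the strong solution of \eqref{eq:NS} starting from $u_0$ exists on $[0,T]$ and satisfies $u(T)=0$.
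\item[(iii)] For some $T>0$, every $u_0$ near $0$ in $V$ is steered to $0$ by a control in $L^2(0,T;E)$.
\end{itemize}
\end{theorem}

\begin{example}
The wave vectors $(1,0)$ and $(1,1)$ give four scalar controls on $\T^2$. The three coordinate vectors give twelve on $\T^3$.
\end{example}

\begin{remark}
It follows that any state reachable from rest in time $T'$ is exactly reachable from every initial state in any time $T>T'$.
\end{remark}

\subsubsection*{Proof of the main result}
We take $m=10$ and use the pulses
\[
\bar u(r)=\eps\chi(r/\tau)\sigma,\qquad \sigma\in F_j,\quad\|\sigma\|\le1,\quad j\in\cZ .
\]
Since $\sigma\cdot\nabla\sigma=0$, they are produced by the controls $\partial_r\bar u+|j|^2\bar u\in E$.

\begin{lemma}\label{lem:NSchain}
If (i) holds, these pulses satisfy the hypothesis of Lemma~\ref{lem:chain}.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:NS}]
Assume (i). We use the known approximate controllability theorem: under (i), any smooth initial state can be steered into any neighborhood of $0$ in $V$, in any positive time, along a strong solution with a control in $L^2$ taking values in $E$. For $d=2$ see \cite{AS06} and \cite[Section~5.2]{GHM}; for $d=3$ see \cite{Shi06,Ner15}. By continuous dependence, the control may be taken smooth and compactly supported.

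A short free evolution makes $u_0$ smooth. We can therefore make $\|u(T/2)\|_V$ as small as we wish. Lemmas~\ref{lem:NSchain} and~\ref{lem:chain} allow us to apply Theorem~\ref{thm:abs} on $[T/2,T]$, and (ii) follows. Clearly (ii) implies (iii).

Assume now that (i) fails, and let $u(T)=0$. Two strong solutions with the same force which agree at time $T$ agree at time $0$ \cite{BT73}. If $\cZ$ generates a proper subgroup, some translation by $y\ne0$ fixes every element of $E$. Comparing $u$ with its translate gives $u_0(\cdot+y)=u_0$. If $d=2$ and all vectors in $\cZ$ have the same length, then $B(v,v)=0$ for $v\in E$. Comparing $u$ with the $E$-valued solution of $\dot v+Av=\eta$, $v(T)=0$, gives $u_0\in E$. In both cases (iii) fails.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:NSchain}]
\emph{Admissible moves.} Let $j\in\cZ$ and $l$ be linearly independent, with $|l|\le CN$, and let $k=l+j$. For a unit vector $v\in F_l$,
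\begin{equation}\label{eq:TNS}
\cT^{\bar u}v=-\eps\tau\big(\Pi_kQ(\sigma,v)+O(\tau N^3)\big).
\end{equation}
Write $\sigma=\operatorname{Re}(ae^{ij\cdot x})$ and $v=\operatorname{Re}(be^{il\cdot x})$. The complex amplitude of $\Pi_kQ(\sigma,v)$ is $i/2$ times the projection onto $k^\perp$ of
\begin{equation}\label{eq:amp}
(a\cdot l)\,b+(b\cdot j)\,a .
\end{equation}
Let $a\perp j$ and $b\perp l$ be unit vectors in the plane of $j$ and $l$. The projection of \eqref{eq:amp} then lies in this plane and has length
\begin{equation}\label{eq:coef}
\frac{|j\times l|\,\big||l|^2-|j|^2\big|}{|j|\,|l|\,|k|}.
\end{equation}
If $d=3$ and $b$ is instead a unit normal to the plane, we obtain $\pm|j\times l|\,|j|^{-1}b$. The phases are arbitrary. When $|l|\ne|j|$, both coefficients are at least $cN^{-2}$, while $\tau N^3\le N^{-7}$. Thus $l\to l+j$ is admissible whenever
\begin{equation}\label{eq:move}
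l\text{ and }j\text{ are linearly independent and }|l|\ne|j| .
\end{equation}

\emph{A seed.} We find a seed $k_0$ and $j\in\cZ$ such that the pair $(k_0,j)$ satisfies \eqref{eq:move}. The controls $\eps\chi(r/\tau)\sigma$ show that $\cK_0$ contains the ball of radius $\eps^2$ in $F_j$ for each $j\in\cZ$. If $\cZ$ contains vectors of different lengths, then it contains two independent vectors of different lengths, because it spans $\R^d$. These give the required pair.

Otherwise $d=3$ and all lengths are equal. Choose independent $j_1,j_2,j_3\in\cZ$ with $j_1\cdot j_2\ge0$ and $l\cdot j_3\ge0$, where $l=j_1+j_2$. Then $|l|>|j_3|$. Let $n$ be a unit normal to $j_1$ and $j_2$. The computation for the normal polarization does not need different lengths. With \eqref{eq:proj}, it shows that $\cK_1\cap F_l$ contains a vector $\eps^4(n\cos(l\cdot x)+o(1))$.

Put $k_0=l+j_3$, and consider the map sending $a\perp j_3$ to the projection onto $k_0^\perp$ of $(a\cdot l)n+(n\cdot j_3)a$. It sends the normal to the plane of $l$ and $j_3$ to a nonzero multiple of itself, since $n\cdot j_3\ne0$. For the same reason $n$ has a nonzero component in that plane. By \eqref{eq:coef}, a nonzero $a$ in the plane therefore has an image with nonzero component in the plane. The map is thus invertible, and it does not depend on $N$. As in Lemma~\ref{lem:chain}, $\cK_2$ contains the ball of radius $\eps^6$ in $F_{k_0}$. The pair $(k_0,j_3)$ satisfies \eqref{eq:move}.

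\emph{Chains.} Let $R=\max_{j\in\cZ}|j|$, $|l|>3R$ and $j\in\cZ$. We can pass from $l$ to $l+j$ in at most three moves. Indeed, if $l$ is parallel to $j$, take $j'\in\cZ$ not parallel to $j$ and use
\[
l\to l+j'\to l+j'+j\to l+j .
\]
Each coordinate vector is a sum of elements of $\cZ$. Hence, for some $R'$, any two points $l,l'$ of the set $\mathcal F=\{l\in\Z^d:\max_i|l_i|\ge R'\}$ are joined by at most $C(|l|+|l'|)$ moves.

Choose the sign of $j$ in the pair $(k_0,j)$ so that $k_0\cdot j\ge0$. The moves $k_0\to k_0+j\to k_0+2j\to\cdots$ satisfy \eqref{eq:move} and lead into $\mathcal F$. Finally, given $k\ne0$, choose $j\in\cZ$ not parallel to $k$ with $k\cdot j\le0$. Then $|k-qj|>|j|$ for $q\ge1$, so the moves $k-qj\to k-(q-1)j$ satisfy \eqref{eq:move}. A bounded number of them lead from $\mathcal F$ to $k$.
\end{proof}

\subsection{The Boussinesq equations}

\subsubsection*{Mathematical formulation}
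Following \cite{FGRT15,GHM}, we consider on $\T^2$ the system
\begin{equation}\label{eq:Bous}
\partial_t\xi+u\cdot\nabla\xi-\nu\Delta\xi=g\,\partial_{x_1}\theta,\qquad
\partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta=\eta,
\end{equation}
where $\xi=\curl u$ and $\nu,\kappa,g>0$. The space $H$ consists of mean-zero pairs $(u,\theta)$ in $L^2$ with $\nabla\cdot u=0$. The buoyancy term is the bounded operator $G$. The control acts only on the temperature, through
\[
E=\spa\{\cos x_1,\ \sin x_1,\ \cos x_2,\ \sin x_2\}.
\]

\subsubsection*{Statement and proof of the main result}

\begin{theorem}\label{thm:B}
For every $(u_0,\theta_0)\in V$ and $T>0$ there is $\eta\in C_c^\infty((0,T);E)$ such that the solution of \eqref{eq:Bous} satisfies $u(T)=0$ and $\theta(T)=0$.
\end{theorem}

\begin{proof}
By \cite[Section~5.3]{GHM}, the system is approximately controllable with this $E$, in any positive time and in every Sobolev space. As in the proof of Theorem~\ref{thm:NS}, it remains to check the hypothesis of Lemma~\ref{lem:chain}. Take $m=20$ and $p(r)=\eps\chi(r/\tau)$.

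We describe $F_l$ by the complex amplitudes $(\xi,\theta)$ of $e^{il\cdot x}$, which changes norms by at most a factor $CN$. In these coordinates $-L$ acts as the matrix $M_l$ below, and we also set
\[
M_l=\begin{pmatrix}-\nu|l|^2&igl_1\\0&-\kappa|l|^2\end{pmatrix},\qquad
K=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
At $l=(1,0)$, the controls with amplitudes $p$ and $p'$ produce $\eps\tau\big((0,1)+O(\tau)\big)$ and $\eps\tau\big((ig,-\kappa)+O(\tau)\big)$. So $(1,0)$ is a seed.

For a pulse with $|j|=1$ and amplitudes $(\bar\xi,\bar\theta)$, the Biot--Savart law gives
\begin{equation}\label{eq:TB}
\cT^{\bar u}=-\frac{j\times l}2\int_0^\tau e^{(\tau-r)M_k}\Big[\bar\xi(r)\diag(1-|l|^{-2},1)-|l|^{-2}\bar\theta(r)K\Big]e^{rM_l}\,dr .
\end{equation}
An integration by parts shows that
\begin{equation}\label{eq:ibp}
\int_0^\tau p'(r)\,e^{(\tau-r)M_k}Ke^{rM_l}\,dr=\eps\tau\big(M_kK-KM_l+O(\tau N^4)\big).
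\end{equation}
The matrix $M_kK-KM_l$ is lower triangular, has size $O(N^2)$, and has diagonal $(igk_1,-igl_1)$. We use two kinds of pulses and their translates. The nonlinear terms vanish on both, and the control is $\bar\theta'+\kappa\bar\theta$.

For $j=\pm(0,1)$, take $\bar\xi=0$ and $\bar\theta=p$ or $p'$. Applied to the vector $(1,0)$, the two operators \eqref{eq:TB} give $\pm\eps\tau l_1/(2|l|^2)$ times
\[
(0,1)+O(\tau N^2)\qquad\text{and}\qquad \big(igl_1,O(N^2)\big)+O(\tau N^4).
\]
So vertical moves are admissible when $l_1\ne0$.

For $j=\pm(1,0)$, take $\bar\xi=p$ and $\bar\theta=(p'+\nu p)/(igj_1)$, so that the vorticity equation holds. By \eqref{eq:TB} and \eqref{eq:ibp},
\[
\cT^{\bar u}=-\tfrac12\eps\tau(j\times l)\big(X+O(\tau N^4)\big),
\]
where $X$ is lower triangular, of size $O(N^2)$, with diagonal entries
\[
\frac{|l|^2-j\cdot l-2}{|l|^2}\qquad\text{and}\qquad\frac{|l|^2+j\cdot l}{|l|^2}.
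\]
The numbers $l_1^2\pm l_1$ are even and nonnegative, and $2$ is not a square. Hence both numerators are nonzero integers when $l_2\ne0$. Then $\|X^{-1}\|\le CN^6$, while $\tau N^4\le N^{-16}$. So horizontal moves are admissible when $l_2\ne0$.

If $k_2\ne0$, we move vertically from $(1,0)$ to $(1,k_2)$ and then horizontally to $k$. A vector $(k_1,0)$ with $k_1\neq0$ is reached from $(k_1,1)$ by one more vertical move.
\end{proof}

\subsection{Exact controllability to trajectories}

\subsubsection*{Mathematical formulation}
We return to \eqref{eq:NS} on $\T^d$, and now let $H$ contain all divergence-free fields in $L^2$, of any mean. For $k\ne0$ choose an orthonormal basis $a_k^1,\dots,a_k^{d-1}$ of $k^\perp$ with $a^q_{-k}=a^q_k$. Put
\[
b_q(x)=\sum_{k\ne0}e^{-|k|}a_k^q\,e^{ik\cdot x},\qquad
E=\spa\{e_1,\dots,e_d,b_1,\dots,b_{d-1}\},
\]
where the $e_i$ are the constant coordinate fields.

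\subsubsection*{Statement of the main result}

\begin{theorem}\label{thm:traj}
Let $\nu,T>0$, and let $\hat u\in C([0,T];V)$ solve \eqref{eq:NS} with $\eta=0$. For every $u_0\in V$ there is $\eta\in C_c^\infty((0,T);E)$ such that the strong solution starting from $u_0$ exists on $[0,T]$ and satisfies $u(T)=\hat u(T)$.
\end{theorem}

\subsubsection*{Proof of the main result}
The following paths are used here and in the next example, with $m=10$. Fix cutoffs $Y_1,\dots,Y_d\in C_c^\infty((0,1);[0,1])$ which equal $1$ on $[\frac13,\frac23]$ and whose derivatives have disjoint supports. Let $I=[s,s+h]$ with $h=N^{-m}$, and let $z\in\R^d$ with $|z|\le\eps$. The \emph{excursion to $z$} on $I$ is the path $y$, and the accompanying profile is $p$, where
\begin{equation}\label{eq:exc}
y_i(t)=z_i\,Y_i\Big(\frac{t-s}h\Big),\qquad p(t)=\eps\chi\Big(\frac{3(t-s)}h-1\Big).
\end{equation}
Note that $p$ does not depend on $z$, that $\int p=\eps h/3$, and that $y=z$ on the support of $p$.

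\begin{proof}[Proof of Theorem~\ref{thm:traj}]
For a smooth path $y$ in $\R^d$, the field
\begin{equation}\label{eq:gal}
u(t,x)=v(t,x-y(t))+\dot y(t)
\end{equation}
solves \eqref{eq:NS} with force $\eta+\ddot y$ if and only if $v$ solves it with force $\eta(t,x+y(t))$.

\emph{The local step.} The solution $\hat u$ is smooth on $[T/2,T]$, and we verify Definition~\ref{def:QH} there. By \eqref{eq:gal} with $v=\hat u$, the control $\ddot y$ is a loop for every excursion $y$. Let $\cL_N$ consist of sums of these loops on non-overlapping intervals.

On $I$ take the excursion to $z$ and the control $\eta=p(t)b$, where $b$ is one of the $2d-1$ generators of $E$. The displacement vanishes at time $t_1$. Linearizing \eqref{eq:gal}, we find that the integral in \eqref{eq:QH} equals $\frac13\eps h\,\Phi_b(z)$, where
\[
\Phi_b(z)=\ip{b(\cdot+z)}{\psi},\qquad \psi=\frac3{\eps h}\int_Ip(r)\,\hat J^*_{r,t_1}\varphi\,dr .
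\]
The vector $\psi$ does not depend on $z$. It satisfies $\|\psi\|\le2$, and $\|P_N\psi\|\ge1/4$ by Lemma~\ref{lem:persist}. Hence, for some generator $b$, the function $\Phi_b$ has a Fourier coefficient of size at least $e^{-2N}$. This function is holomorphic and bounded by a constant on $\{|\operatorname{Im}z|<1/2\}$. Lemma~\ref{lem:analytic} gives a real $z$ with $|z|\le\eps$ and
\[
|\Phi_b(z)|\ge\exp(-CN\log^2N).
\]
This proves \eqref{eq:QH}. By Theorem~\ref{thm:abs}, it remains to steer $u_0$ close to $\hat u(T/2)$ in $V$ at time $T/2$.

\emph{The global step.} Let the solution evolve freely up to a small time $t_0$, so that $u(t_0)$ is smooth. Let $\bar c$ be the mean of $u(t_0)-\hat u(T/2)$. Let $v$ be the affine path on $[t_0,T/2]$ from $u(t_0)-\bar c$ to $\hat u(T/2)$. It solves the equation with the smooth, mean-zero force $F=\dot v+Av+B(v,v)$.

The translates of $b_1,\dots,b_{d-1}$ span a dense subspace of the mean-zero fields in $V$. Approximate $F$ by a step function with values in this span. Then replace each value $\sum_{i=1}^nc_ib_{q_i}(\cdot+z_i)$ by a rapid cycle through the terms $nc_ib_{q_i}(\cdot+z_i)$, with smooth cutoffs and short gaps between them. We obtain forces $F_\alpha$ such that
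\[
\int_{t_0}^te^{-(t-r)A}(F_\alpha-F)(r)\,dr\to0\qquad\text{in }C([t_0,T/2];V).
\]
Each has the form $F_\alpha(t,x)=\eta_\alpha(t,x+y_\alpha(t))$ with $\eta_\alpha\in C_c^\infty((t_0,T/2);E)$. The path $y_\alpha$ is unconstrained during the gaps. We may therefore take it smooth, equal to $(t-t_0)\bar c$ near $t_0$, and equal to $0$ near $T/2$.

The solutions $v_\alpha$ with force $F_\alpha$ and initial value $v(t_0)$ eventually exist on the whole interval, and they converge to $v$. By \eqref{eq:gal}, the control $\eta_\alpha+\ddot y_\alpha$ steers $u(t_0)$ to $v_\alpha(T/2)$, which tends to $\hat u(T/2)$.
\end{proof}

\subsection{No-slip walls and localized actuators}

\subsubsection*{Mathematical formulation}
Let $D\subset\R^d$, $d\in\{2,3\}$, be smooth, bounded and connected. We consider \eqref{eq:NS} with $u=0$ on $\partial D$. Now $H$ is the space of divergence-free $L^2$ fields tangent to the boundary, $A$ is the Stokes operator, $G=0$, and controls act through the Leray projection.

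Let $\cO\subset D$ be open and nonempty. Choose coordinates so that the ball $B_{4R}$ about the origin lies in $\cO$. Fix divergence-free fields $\sigma_1,\dots,\sigma_d\in C_c^\infty(B_{4R})$ with $\sigma_i=e_i$ on $B_{3R}$. Fix also a radial function $\beta\in C_c^\infty(B_R)$ whose Fourier transform satisfies
\begin{equation}\label{eq:beta}
\hat\beta(k)\ge ce^{-|k|},\qquad k\in\R^d .
\end{equation}
One may take $\beta(x)=\sum_{n\ge1}e^{-n}n^d(\beta_0*\beta_0)(nx)$, where $\beta_0$ is a radial mollifier with small support. We let $E$ be spanned by the fields
\[
\sigma_i,\quad\Delta\sigma_i,\quad\sigma_i\cdot\nabla\sigma_i\quad(1\le i\le d),\qquad \curl(\beta e).
\]
Here $e\in\{e_1,e_2,e_3\}$ if $d=3$, and $e$ is the normal to the plane if $d=2$. Thus $E\subset C_c^\infty(\cO;\R^d)$ has dimension at most $7$ if $d=2$, and at most $12$ if $d=3$.

\subsubsection*{Statement of the main result}

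\begin{theorem}\label{thm:wall}
Let $\nu>0$.
\begin{itemize}
\item[(i)] For every $T>0$ there is $\delta_0>0$ such that every $u_0$ with $\|u_0\|_V\le\delta_0$ is steered to $u(T)=0$ by a control in $C_c^\infty((0,T);E)$.
\item[(ii)] For every $u_0\in H$ there are $T>0$ and a control in $C_c^\infty((0,T);E)$ for which a Leray--Hopf solution starting from $u_0$ (the unique one if $d=2$) satisfies $u(T)=0$.
\end{itemize}
\end{theorem}

\subsubsection*{Proof of the main result}
We need a spectral inequality for the vorticity on a shrinking ball. It is a variant of the inequality of Chaves-Silva and Lebeau \cite{CSL16}, and is proved in the appendix.

\begin{lemma}\label{lem:spectral}
For large $N$, every $\varphi\in H_N$ satisfies
\[
\sup_{|x|\le\eps}|\curl\varphi(x)|\ge\exp(-N^{6/5}\log^4N)\,\|\varphi\| .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Let $y$ be an excursion as in \eqref{eq:exc}. At most one $\dot y_i$ is nonzero at any time. Hence $\bar u=\sum_i\dot y_i\sigma_i$ solves \eqref{eq:NS} with the control
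\[
\zeta=\sum_i\big(\ddot y_i\,\sigma_i-\dot y_i\,\Delta\sigma_i+\dot y_i^2\,\sigma_i\cdot\nabla\sigma_i\big)\in E .
\]
Let $\cL_N$ consist of sums of these loops on non-overlapping intervals. We verify Definition~\ref{def:QH} along $\hat u=0$.

On $I$ take the excursion to $z$ and the control $\eta=p(t)\curl(\beta e)$. Let $y$ now denote the whole path belonging to $\zeta+\zeta'$, so that $|y|\le\eps$ and $y(t_1)=0$. On $B_{3R}$ the trajectory is the uniform flow $\dot y$. Using the heat semigroup of $\R^d$, put
\[
\Psi(t,x)=\int_s^tp(r)\,(e^{(t-r)\Delta}\beta)(x-y(t)+z)\,dr .
\]
Since $y=z$ on the support of $p$, we have $\partial_t\Psi+\dot y\cdot\nabla\Psi-\Delta\Psi=p\beta$. Since $t_1-s\le N^{-4}$, the function $\Psi$ and its spatial derivatives are $O(e^{-cN^4})$ for $|x|\ge2R$.

Let $\vartheta\in C_c^\infty(B_{3R})$ equal $1$ on $B_{2R}$. The field $\curl(\vartheta\Psi e)$ is divergence free and compactly supported. It solves the linearized equation with force $\eta$, up to an error $O(e^{-cN^4})$ in $L^2$. By \eqref{eq:J}, the integral in \eqref{eq:QH} therefore equals
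\begin{equation}\label{eq:pair}
\int\vartheta(x)\,\Psi(t_1,x)\;e\cdot\curl\varphi(x)\,dx+O(e^{-cN^4}).
\end{equation}

Write $\varphi=\sum a_n\phi_n$, where the $\phi_n$ are orthonormal Stokes eigenfunctions with eigenvalues $\lambda_n\le N^2$. The vorticities $\xi_n=\curl\phi_n$ satisfy $-\Delta\xi_n=\lambda_n\xi_n$ in $D$. Consider
\[
f_n(t)=\int\vartheta(x)\,(e^{t\Delta}\beta)(x+z)\,\xi_n(x)\,dx .
\]
Integration by parts gives $f_n'=-\lambda_nf_n+O(e^{-cN^4})$ for $t\le N^{-4}$. Since $\beta$ is radial, the mean value property of the Helmholtz equation gives $f_n(0)=\hat\beta(\sqrt{\lambda_n})\,\xi_n(-z)$. Thus \eqref{eq:pair} equals $e\cdot\curl\tilde\varphi(-z)+O(e^{-cN^4})$, where
\[
\tilde\varphi=\sum a_nm_n\phi_n,\qquad m_n=\hat\beta(\sqrt{\lambda_n})\int_Ip(r)\,e^{-\lambda_n(t_1-r)}\,dr .
\]
The field $\tilde\varphi\in H_N$ depends on neither $z$ nor $e$, and $m_n\ge e^{-2N}$ by \eqref{eq:beta}. Lemma~\ref{lem:spectral} provides $z$ and $e$ for which \eqref{eq:QH} holds. Part (i) now follows from Theorem~\ref{thm:abs}.

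For (ii), an unforced Leray--Hopf solution satisfies $\int_0^\infty\|u\|_V^2\,dt<\infty$. It therefore enters the ball of part (i) at some time, and we apply (i) from that time on.
\end{proof}

\appendix

\section{Supplemental Bounds}

\subsection{Propagation of smallness}
We record a standard fact, keeping track of the radius.

\begin{lemma}\label{lem:analytic}
Let $\mathcal U\subset\C^n$ be open and connected with $0\in\mathcal U$, and let $\cK\subset\mathcal U$ be compact. There are $c,C>0$ such that, for all small $\rho$, every holomorphic function $\Phi$ on $\mathcal U$ with $|\Phi|\le1$ satisfies
\[
\sup_{\cK}|\Phi|\le C\Big(\sup_{x\in\R^n,\ |x|\le\rho}|\Phi(x)|\Big)^{c/\log(1/\rho)} .
\]
\end{lemma}

\begin{proof}
Denote the supremum on the right by $\alpha$. A polynomial of degree $q$ which is bounded by $1$ on the real ball of radius $\rho$ is bounded by $(Cr/\rho)^q$ on the complex ball of radius $r\ge\rho$. Near $0$, the Taylor polynomial of $\Phi$ of degree $q$ differs from $\Phi$ by at most $(C|z|)^q$. For a small fixed $r$ we therefore have
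\[
\sup_{|z|\le r}|\Phi(z)|\le(Cr/\rho)^q\big(\alpha+(C\rho)^q\big)+(Cr)^q\le\rho^{-q}\alpha+2^{1-q}.
\]
Taking $q=\lfloor\log(1/\alpha)/\log(2/\rho)\rfloor$ proves the claim on this ball. Hadamard's three circles theorem, applied along a finite chain of balls, extends it to $\cK$.
\end{proof}

\subsection{The spectral inequality}

\begin{proof}[Proof of Lemma~\ref{lem:spectral}]
Let $\varphi=\sum a_n\phi_n\in H_N$ be a unit vector and $\xi=\curl\varphi$. We have $\|\xi\|=\|A^{1/2}\varphi\|\ge c$ and $\|\xi\|_{H^1}\le C\|A\varphi\|\le CN\|\xi\|$. By the trace inequality,
\[
\int_{\dist(x,\partial D)<r}|\xi|^2\,dx\le Cr\|\xi\|\,\|\xi\|_{H^1}\le CrN\|\xi\|^2 .
\]
Hence there is a point $x_*$ with $\dist(x_*,\partial D)\ge c/N$ and $|\xi(x_*)|\ge c$.

As in \cite{JL99}, we pass to the harmonic function
\[
U(s,x)=c_0N^{-3}\sum a_n\cosh(s\sqrt{\lambda_n})\,\xi_n(x),\qquad (s,x)\in\R\times D .
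\]
Elliptic regularity gives $\|\curl\psi\|_{L^\infty}\le CN^3\|\psi\|$ for $\psi\in H_N$. So we may fix $c_0$ such that $|U(s,x)|\le e^{N|s|}$. Also $|U(0,x_*)|\ge cN^{-3}$.

We first move away from the wall. Let $r_0\le1$ be a radius for the interior ball condition of $D$. If $\dist(x_*,\partial D)\ge r_0/32$, put $\ell=0$ and let $\mathcal B_0\subset\R\times D$ be the ball of radius $r_0/32$ about $(0,x_*)$. Otherwise put
\[
r_i=32^{\ell-i}\dist(x_*,\partial D),\qquad 0\le i\le\ell,
\]
with $\ell$ maximal such that this $r_0$ does not exceed the interior ball radius. Let $\mathcal B_i\subset\R\times D$ be the ball of radius $r_i$ about $(0,x_i)$, where $x_i$ lies on the inner normal through $x_*$ at distance $r_i$ from the wall. In both cases $32^\ell\le CN$, the radius of $\mathcal B_0$ is bounded below, and $\mathcal B_\ell$ is centered at $(0,x_*)$. With dilations taken about the centers,
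\[
\tfrac12\mathcal B_{i+1}\subset\tfrac{63}{64}\mathcal B_i .
\]

Let $M_i(\rho)$ be the root mean square of $U$ over $\rho\mathcal B_i$. Since $U$ is harmonic, $\log M_i$ is a nondecreasing convex function of $\log\rho$. As $\log_2(64/63)>1/64$, we obtain
\[
M_{i+1}(\tfrac12)\le CM_i(\tfrac{63}{64})\le CM_i(\tfrac12)^{1/64}e^{Nr_i}.
\]
The numbers $L_i=-\log M_i(\frac12)$ thus satisfy $L_i\le64(L_{i+1}+N32^{-i}+C)$. The mean value property gives $L_\ell\le C\log N$. Consequently
\begin{equation}\label{eq:L0}
L_0\le C\,64^\ell\log N+C\,2^\ell N\le CN^{6/5}\log N .
\end{equation}

It remains to work in the interior. The ball $\frac12\mathcal B_0$ and the origin lie in a fixed compact connected subset of $(-1,1)\times D$. On a fixed complex neighborhood of this set, $U$ extends holomorphically with bound $Ce^{2N}$. Put $\alpha=\sup_{|x|\le\eps}|U(0,x)|$. By Lemma~\ref{lem:analytic},
\[
|U(0,\cdot)|\le Ce^{2N}\alpha^{c/\log(1/\eps)}
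\]
on a fixed complex ball about $0$. The series $U(s,\cdot)=\sum_qs^{2q}(-\Delta)^qU(0,\cdot)/(2q)!$ and Cauchy's estimates give the same bound on a fixed ball about the origin of $\R^{1+d}$. A second application of Lemma~\ref{lem:analytic}, now with a fixed radius, gives it on $\frac12\mathcal B_0$ with a smaller $c$. Comparison with \eqref{eq:L0} yields $\log(1/\alpha)\le CN^{6/5}\log^3N$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APS11} Y. Abbasi-Yadkori, D. P\'al and C. Szepesv\'ari, Improved algorithms for linear stochastic bandits, \emph{Adv. Neural Inf. Process. Syst.} 24 (2011).

\bibitem{Agr14} A. Agrachev, Some open problems, in \emph{Geometric Control Theory and Sub-Riemannian Geometry}, Springer, 2014.

\bibitem{AS05} A. Agrachev and A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).

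\bibitem{AS06} A. Agrachev and A. Sarychev, Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing, \emph{Comm. Math. Phys.} 265 (2006).

\bibitem{AI95} S. Avdonin and S. Ivanov, \emph{Families of Exponentials}, Cambridge University Press, 1995.

\bibitem{BT04} V. Barbu and R. Triggiani, Internal stabilization of Navier--Stokes equations with finite-dimensional controllers, \emph{Indiana Univ. Math. J.} 53 (2004).

\bibitem{BT73} C. Bardos and L. Tartar, Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, \emph{Arch. Rational Mech. Anal.} 50 (1973).

\bibitem{BDP26} R. Buffe, A. Duca and H. Parada, Saturation on compact manifolds via Stone--Weierstrass type theorem, and forced nonlinear PDEs, arXiv:2610.29914.

\bibitem{CZ05} C. Castro and E. Zuazua, Unique continuation and control for the heat equation from an oscillating lower dimensional manifold, \emph{SIAM J. Control Optim.} 43 (2005).

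\bibitem{CSL16} F. W. Chaves-Silva and G. Lebeau, Spectral inequality and optimal cost of controllability for the Stokes system, \emph{ESAIM Control Optim. Calc. Var.} 22 (2016).

\bibitem{Cor07} J.-M. Coron,\emph{Control and Nonlinearity}, American Mathematical Society, 2007.

\bibitem{CF96} J.-M. Coron and A. Fursikov, Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary, \emph{Russian J. Math. Phys.} 4 (1996).

\bibitem{CL14} J.-M. Coron and P. Lissy, Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components, \emph{Invent. Math.} 198 (2014).

\bibitem{CMS20} J.-M. Coron, F. Marbach and F. Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem{FR71} H. O. Fattorini and D. L. Russell, Exact controllability theorems for linear parabolic equations in one space dimension, \emph{Arch. Rational Mech. Anal.} 43 (1971).

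\bibitem{FGIP04} E. Fern\'andez-Cara, S. Guerrero, O. Imanuvilov and J.-P. Puel, Local exact controllability of the Navier--Stokes system, \emph{J. Math. Pures Appl.} 83 (2004).

\bibitem{FGRT15} J. F\"oldes, N. Glatt-Holtz, G. Richards and E. Thomann, Ergodic and mixing properties of the Boussinesq equations with a degenerate random forcing, \emph{J. Funct. Anal.} 269 (2015).

\bibitem{FI99} A. Fursikov and O. Imanuvilov, Exact controllability of the Navier--Stokes and Boussinesq equations, \emph{Russian Math. Surveys} 54 (1999).

\bibitem{GHM} N. Glatt-Holtz, D. Herzog and J. Mattingly, Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations, \emph{Ann. PDE} 4 (2018); arXiv:1706.01997.

\bibitem{HM06} M. Hairer and J. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).

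\bibitem{JL99} D. Jerison and G. Lebeau, Nodal sets of sums of eigenfunctions, in \emph{Harmonic Analysis and Partial Differential Equations}, University of Chicago Press, 1999.

\bibitem{Kha01} A. Khapalov, Mobile point controls versus locally distributed ones for the controllability of the semilinear parabolic equation, \emph{SIAM J. Control Optim.} 40 (2001).

\bibitem{LR95} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem{Mar26} F. Marbach, Time-iteration methods for controllability, arXiv:2602.19272.

\bibitem{Ner15} V. Nersesyan, Approximate controllability of Lagrangian trajectories of the 3D Navier--Stokes system by a finite-dimensional force, \emph{Nonlinearity} 28 (2015).

\bibitem{Ner21} V. Nersesyan, A proof of approximate controllability of the 3D Navier--Stokes system via a linear test, \emph{SIAM J. Control Optim.} 59 (2021).

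\bibitem{NR25} V. Nersesyan and M. Rissel, Localized and degenerate controls for the incompressible Navier--Stokes system, \emph{Comm. Pure Appl. Math.} 78 (2025).

\bibitem{Rom04} M. Romito, Ergodicity of the finite dimensional approximation of the 3D Navier--Stokes equations forced by a degenerate noise, \emph{J. Stat. Phys.} 114 (2004).

\bibitem{Shi06} A. Shirikyan, Approximate controllability of three-dimensional Navier--Stokes equations, \emph{Comm. Math. Phys.} 266 (2006).

\bibitem{Shi07} A. Shirikyan, Exact controllability in projections for three-dimensional Navier--Stokes equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24 (2007).

\bibitem{Shi08} A. Shirikyan, Euler equations are not exactly controllable by a finite-dimensional external force, \emph{Phys. D} 237 (2008).

\bibitem{Xia23} S. Xiang, Small-time local stabilization of the two-dimensional incompressible Navier--Stokes equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 40 (2023).

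\end{thebibliography}

\end{document}
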